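# A space curve all of whose tangent lines meet it again

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1932 Terracini asked whether there is a nonplanar algebraic curve whose general tangent line meets the curve at a second point. In characteristic zero the answer was conjectured to be no. We show that it is yes. For every $k\ge0$ we construct such a curve in $\mathbb P^3$, irreducible, of geometric genus $9$ and degree $100+48k$.

## 1. Introduction

An irreducible nondegenerate curve $X\subset\mathbb P^r$, $r\ge3$, is *tangentially degenerate* if its general tangent line meets $X$ at a point other than the point of contact. Terracini [T, p. 143] asked whether such curves exist over $\mathbb C$.

**Previous results.** At a point of the normalization of a space curve, the *vanishing sequence* $0<\nu_1<\nu_2<\nu_3$ lists the orders of vanishing of planes. A complex space curve was known not to be tangentially degenerate in the following cases.

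* At every point $\nu_1=1$ (Kaji [K1]).
* Every branch has a parametrization $(t^{\nu_1},t^{\nu_2},t^{\nu_3})$ with relatively prime exponents (Bolognesi–Pirola [BP], who report an independent proof by Coskun, Elkies, Farkas, Harris and Starr).
* At every point $\gcd(\nu_1,\nu_2,\nu_3)=1$ (Kaji [K2]).

Bolognesi and Pirola [BP, Introduction] conjectured that no complex space curve is tangentially degenerate, whatever its singularities. Nonexistence in characteristic zero is also assumed, as hypothesis $(\dagger)$, in [BV]. Examples were known among analytic arcs (see [BP]) and in positive characteristic [K1, EH, F1, F2].

We disprove the conjecture. Let $C$ be the smooth projective curve of genus $9$ given by
$$s^4=\tau^8+14\tau^4+1,$$
and let $\sigma$ be its automorphism $(\tau,s)\mapsto(\tau,-is)$.

**Theorem.** *For every integer $k\ge0$ there is a morphism $\varphi:C\to\mathbb P^3$, defined over $\overline{\mathbb Q}$, whose image $X_k$ has the following properties.*

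1. *For general $P\in C$, the points $\varphi(P),\varphi(\sigma P),\varphi(\sigma^2P),\varphi(\sigma^3P)$ span $\mathbb P^3$, and $\varphi(\sigma P)$ lies on the tangent line to $X_k$ at $\varphi(P)$. In particular, $X_k$ is tangentially degenerate.*
2. *The map $C\to X_k$ is birational, and $\deg X_k=100+48k$.*
3. *At each of the eight points with $s=0$, the vanishing orders are $\{0,\,12,\,4+12k,\,16+12k\}$.*

So tangentially degenerate curves exist over every algebraically closed field of characteristic zero. The orders in (3) have greatest common divisor $4$, so Kaji's coprimality hypothesis cannot be removed.

**Method.** We follow Piene's idea [P] of replacing the tangent line by the whole flag of osculating spaces, and reading projective invariants from the degeneration of the jet maps. If $\sigma$ moves each point along its tangent line, the osculating flag at $P$ is spanned by the orbit of $P$. The tangency condition then becomes a cyclic linear differential system of rank four, whose coefficients determine the inflections (Lemma 1).

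The new step is to construct such a system with four independent algebraic solutions on one irreducible curve. We obtain them from two copies of a Lamé equation.

Two ingredients come from elsewhere. Automorphisms that move points along tangent lines were used in positive characteristic in [EH, F1]. The algebraic solutions of the Lamé equation of index $1/6$ are classical and come from Klein's octahedral forms (see [B]). We verify directly what we need about them.

Part (1) is proved in §§2–5, and parts (2) and (3) in §6.

## 2. The osculating flag

Put $W=\tau^8+14\tau^4+1$, which has eight simple roots. We work in the field $\mathbb C(C)(u)$, where $u^2=s$, and extend $\sigma$ by $\sigma u=\exp(-\pi i/4)\,u$. For a constant $\lambda\ne0$, to be fixed in §4, put
$$\partial=\lambda s\,\frac d{d\tau}.\qquad\text{Then}\quad \partial\sigma=i\,\sigma\partial .$$
A nonzero vector $f\in u^{-1}\mathbb C(C)^4$ defines a morphism $C\to\mathbb P^3$, and it satisfies $\sigma^4f=-f$.

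**Lemma 1.** *Suppose that $f\in u^{-1}\mathbb C(C)^4$ has $\mathbb C$-linearly independent entries and that*
$$\partial f=\alpha f+\beta\,\sigma f,\qquad \alpha,\beta\in\mathbb C(C).\tag{1}$$
*Put $\alpha_l=i^l\sigma^l\alpha$, $\beta_l=i^l\sigma^l\beta$ and $\Delta=\det(f,\sigma f,\sigma^2f,\sigma^3f)$. Then, for $l=1,2,3$,*
$$f\wedge\partial f\wedge\dots\wedge\partial^lf=\beta_0^{\,l}\beta_1^{\,l-1}\cdots\beta_{l-1}\;f\wedge\sigma f\wedge\dots\wedge\sigma^lf,\tag{2}$$
*and*
$$\partial\Delta=(\alpha_0+\alpha_1+\alpha_2+\alpha_3)\Delta.\tag{3}$$
*Moreover $\Delta\neq0$, and the morphism $\varphi$ defined by $f$ satisfies part (1) of the Theorem.*

*Proof.* Applying $\sigma^l$ to (1) gives
$$\partial(\sigma^lf)=\alpha_l\,\sigma^lf+\beta_l\,\sigma^{l+1}f.$$
This implies (2) by induction. It also implies (3), because $\sigma^4f=-f$.

The Wronskian of linearly independent functions is nonzero. So (2) with $l=3$ gives $\beta\neq0$ and $\Delta\ne0$. Hence the four points $\varphi(\sigma^lP)$ are independent for general $P$. By (2), the $l$-th osculating space at $P$ is spanned by $\varphi(P),\dots,\varphi(\sigma^lP)$. ∎

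## 3. A polynomial identity

Throughout the paper we abbreviate
$$e=i-1,\qquad j=i+1.$$
Thus $ej=-2$, $ij=e$ and $ie=-j$. For indeterminates $a,b,\xi$, put
$$T=ab,\quad K=a+b,\quad p=\xi+T,\quad q=\xi-T,\quad N=2T-3,\quad c=12T-\tfrac{45}2,$$
$$x_+=p+a^2=\xi+aK,\qquad x_-=q-b^2=\xi-bK,$$
$$G=pq-2aq-2bp-c,\qquad H=(a-b)pq-c\left(T-\tfrac52\right).$$
The involution
$$\iota:(a,b,\xi)\mapsto(-b,-a,-\xi)$$
fixes $T$, $G$ and $H$. It sends $K$ to $-K$ and $x_\pm$ to $-x_\mp$.

Define
$$\begin{aligned}
v_3&=p-6a+\tfrac{15}2e,\\
v_2&=6a^2+(15-2T)a+30-6T,\\
v_1&=\left(T-5a+b-\tfrac{15}2\right)p+10Ta+(30-6T)b-2T^2+39T-45,
\end{aligned}$$
and
$$\begin{aligned}
w_4&=(ea-3)v_3+ev_2,\\
w_3&=(q-2a-3b)v_3+(jb-2)v_2-2v_1,\\
w_2&=2x_+v_3+(2a+b-T-i\xi)v_2-(1+ea)v_1,\\
w_1&=-x_-v_2-(p+b)v_1.
\end{aligned}\tag{4}$$

**Lemma 2.** *Put $\Theta=T-1-a+b+i(\xi-K)$. In $\mathbb C[a,b,\xi]$, modulo $G$,*
$$\begin{aligned}
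-(4+eb)w_4+ew_3&\equiv Nv_3,\\
(4a+3b-p)w_4-(3+ja)w_3-2w_2&\equiv Nv_2,\\
-3x_-w_4+(i\xi-T-2a-3b)w_3+(eb-2)w_2-jw_1&\equiv Nv_1,\\
2x_+w_3+(q+2a+b)w_2+(ja-1)w_1&\equiv0,\\
x_-w_2+(T+b+i\xi)w_1&\equiv3\Theta H.
\end{aligned}\tag{5}$$

*Proof.* This is a direct expansion, whose intermediate results we record. Use $a,b,p$ as variables. The relation $G\equiv0$ reads
$$p^2\equiv2(a+b+T)p+c-4Ta,\tag{6}$$
so every polynomial has a unique remainder of degree at most one in $p$. From (4) and the definition of $H$, the remainders are
$$\begin{aligned}
w_4\equiv{}&(ea-3)p+(3-2eT)a+e\left(\tfrac{15}2-6T\right),\\[3pt]
w_3\equiv{}&\left(4a-3b-2T+\tfrac{15}2j\right)p+\big((6i-2)T-15j\big)a\\
&+e\left(\tfrac{15}2-6T\right)b-2eT^2-6T+\tfrac{15}2,\\[3pt]
w_2\equiv{}&\left[-(3+i)a^2+\left(jT-\tfrac{21+15i}2\right)a+3b+(4+5i)T-\tfrac{15}2-15i\right]p\\
&+(15j-4iT)a^2+(15+45i-24iT)a,\\[3pt]
w_1\equiv{}&\left[4a^2-3b^2+\left(T-\tfrac{15}2\right)b-5T+15\right]p\\
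&-8Ta^2+c(5a-3b)-24T^2+\tfrac{345}2T-\tfrac{675}4,\\[3pt]
H\equiv{}&2(a^2-b^2)p+H_0,\qquad H_0=(a-b)(c-4Ta)-c\left(T-\tfrac52\right).
\end{aligned}$$
Insert these in (5), apply (6) once, and replace $ab$ by $T$. The first four left-hand sides become $Nv_3$, $Nv_2$, $Nv_1$ and $0$. Both sides of the last congruence become
$$\begin{aligned}
&3\left[2(jT-1+ea+jb)(a^2-b^2)+iH_0\right]p\\
&\qquad+6i(c-4Ta)(a^2-b^2)-3(eT+1+ja+eb)H_0.\qquad∎
\end{aligned}$$

Fix $k\ge0$ and put
$$n=\tfrac16+2k.$$

**Lemma 3.** *There are real algebraic numbers $a,b,\xi$ such that*
$$N=n(n+1),\qquad G=H=0,\qquad x_+x_-\ne0.$$

*Proof.* The first condition prescribes the rational number $T=(n^2+n+3)/2>0$, and hence also $c$ and $d:=c(T-\frac52)$. For real $\Pi\ne0$ put
$$\delta=\frac d\Pi,\quad K=\sqrt{\delta^2+4T},\quad a=\frac{K+\delta}2,\quad b=\frac{K-\delta}2,\quad \xi=\frac{\Pi-c+2T\delta}{2K}.$$
Then $ab=T$ and $2aq+2bp=\Pi-c$. So $G=H=0$ provided that $pq=\Pi$. This last condition is equivalent to the vanishing of
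$$F(\Pi):=4K^2(\xi^2-T^2-\Pi)=(\Pi-c)^2-16T\Pi-16T^3+4Td-\frac{4d(d+Tc)}\Pi .$$
Every root of $F$ is algebraic, and at a root we have
$$x_+x_-=\xi^2+\delta K\xi-TK^2=\Pi-3T^2+\frac d2-\frac{cd}{2\Pi}.\tag{7}$$

Suppose $k=0$. Then $T=\frac{115}{72}$, $c=-\frac{10}3$, $d=\frac{325}{108}$ and $d+Tc<0$. Thus $F\to+\infty$ as $\Pi\to-\infty$, and $F\to-\infty$ as $\Pi\to0^-$. Choose a negative root. Since $d/2<3T^2$ and $cd<0$, formula (7) gives $x_+x_-<0$.

Suppose $k\ge1$. Then $T>\frac52$, so $c,d>0$. We have
$$F(3c)=-\tfrac{295}3c-30T^2<0,$$
so $F$ has a root $\Pi>3c$. The right side of (7) is increasing for $\Pi>0$. Its value at $3c$ is $T^2+\frac{37}2T-\frac{195}4>0$. Hence $x_+x_->0$. ∎

From now on $a,b,\xi$ are these numbers. For $k=0$ they are approximately $0.76$, $2.10$ and $-0.56$. We write $v_l^\iota,w_l^\iota$ for the values of the polynomials $v_l,w_l$ at $(-b,-a,-\xi)$. Both $v_3$ and $v_3^\iota$ have imaginary part $15/2$, so
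$$v_3\ne0,\qquad v_3^\iota\ne0.\tag{8}$$

## 4. Algebraic solutions of a Lamé equation

Choose $\lambda$ with $108\lambda^4=x_+x_-$. The polynomials
$$t=\tau(\tau^4-1),\qquad\chi=\tau^{12}-33\tau^8-33\tau^4+1$$
satisfy the classical identities
$$t'W-\tfrac34tW'=-\chi,\qquad \chi^2=W^3-108t^4,\qquad 7W'^2-8WW''=-1344\,t^2.$$
Put
$$Q=\sqrt{-108}\,\lambda\,\frac t{s^3},\qquad R=\partial Q=-\sqrt{-108}\,\lambda^2\frac\chi{s^6}.$$
The first two identities give
$$R^2=Q^4-x_+x_-,\qquad\partial R=2Q^3,\qquad\sigma Q=-iQ,\qquad\sigma R=-R.\tag{9}$$
So $(Q,R)$ defines a map $\pi$ from $C$ onto the smooth projective genus one curve $E$ with equation $R^2=Q^4-x_+x_-$.

Let $P_h=(\tau_h,0)$, $1\le h\le8$, be the points of $C$ with $s=0$, and let $U$ be their complement. On $U$, including the points over $\tau=\infty$, the vector field $\partial$ is regular and nowhere zero, and $Q,R$ are regular. The double cover $u^2=s$ is unramified over $U$. We compute regularity and orders of elements of $u^{-1}\mathbb C(C)$ using local branches of $u$. Their orders at $P_h$ are then half-integers.

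**Lemma 4.** *There is a two-dimensional space $\Lambda=\langle\psi_1,\psi_2\rangle\subset u^{-1}\mathbb C(C)$ of solutions of*
$$\partial^2\psi=n(n+1)Q^2\psi\tag{10}$$
*with the following properties.*

* *(a) Its elements are regular on $U$, and $\sigma$ acts on $\Lambda$ by a scalar $\varepsilon\neq0$.*
* *(b) Every endomorphism of $\Lambda$ is a $\mathbb C$-linear combination of restrictions of field automorphisms that commute with $\partial$ and fix $\mathbb C(E)$ pointwise.*
* *(c) At $P_h$, the orders of $\psi_1$ and $\psi_2-\tau_h\psi_1$ are $-3n$ and $3n+3$ respectively.*

*Proof.* For $n=1/6$ take $\psi_1=1/u$ and $\psi_2=\tau/u$. Since $u^8=W$,
$$\frac{\partial^2\psi_1}{\psi_1}=\lambda^2s^2\,\frac{7W'^2-8WW''}{64W^2}=-21\lambda^2\frac{t^2}{s^6}=\frac7{36}Q^2.$$
The Wronskian $\psi_1\partial\psi_2-\psi_2\partial\psi_1$ is the constant $\lambda$, so $\psi_2$ is also a solution. Properties (a) and (c) are immediate.

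The automorphisms
$$(\tau,u)\mapsto(-\tau,iu),\qquad(\tau,u)\mapsto(1/\tau,iu/\tau)$$
commute with $\partial$ and fix $Q$, hence also $R$. They send $(\psi_1,\psi_2)$ to $(-i\psi_1,i\psi_2)$ and $(-i\psi_2,-i\psi_1)$ respectively. These two maps generate the algebra $\operatorname{End}\Lambda$, which proves (b).

To pass from $n$ to $n+2$, use the contiguity operator
$$\psi\longmapsto\tilde\psi=Q\,\partial\psi+(n+1)R\psi.$$
By (9) and (10),
$$\partial\tilde\psi=(n+2)\big(R\,\partial\psi+(n+1)Q^3\psi\big),\qquad\partial^2\tilde\psi=(n+2)(n+3)Q^2\tilde\psi.$$
The operator is injective on $\Lambda$. Indeed, a nonzero element of its kernel would locally be a multiple of $Q^{-n-1}$, which is unbounded near $\tau=0$. The operator preserves (a), with $\varepsilon$ replaced by $-\varepsilon$, and it preserves (b).

For (c), let $z$ be the local coordinate on $E$ at $\pi(P_h)$ with $\partial=d/dz$. By (9), $Q\sim\pm1/z$, so $z$ has order $3$ at $P_h$. The exponents of (10) in $z$ are $-n$ and $n+1$. The operator sends a leading term $z^\kappa$ to $\pm(\kappa-n-1)z^{\kappa-2}$. Thus $\tilde\psi_1$ has exponent $-n-2$. The solution $\tilde\psi_2-\tau_h\tilde\psi_1$ has a larger exponent, which must be $n+3$. ∎

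## 5. Construction of the curve

Define two functions on $E$:
$$y=-\frac{R+KQ}{Q^2-x_+},\qquad\varrho=-i(Q^2+\xi)+jaQy.$$
Define operators on $\mathbb C(C)(u)$ by
$$\nabla=\partial-Qy-T-b,\qquad S=\varrho\,\sigma,\qquad D_\zeta=\nabla-Q^2+\zeta S\quad(\zeta\in\mathbb C).$$

**Lemma 5.** *The following formulas hold:*
$$\begin{aligned}
R\cdot1&=-(Q^2-x_+)y-KQ,&\qquad R\cdot y&=-(Q^2+x_-)+KQy,\\
\nabla1&=-Qy-(T+b),&\nabla y&=-Q-(T-a)y,\\
S1&=-i(Q^2+\xi)+jaQy,&Sy&=-i(Q^2-\xi)y-jbQ.
\end{aligned}\tag{11}$$

*Proof.* The left column restates the definitions. Since $x_+-x_-=K^2$, we have
$$(R+KQ)(R-KQ)=(Q^2-x_+)(Q^2+x_-),$$
which gives the formula for $Ry$. Eliminating $R$ from the first row gives
$$(Q^2-x_+)y^2+2KQy-(Q^2+x_-)=0.\tag{12}$$
The partial derivative of the left side with respect to $y$ is $-2R$. Differentiating (12) therefore gives $\partial y=Qy^2+Ky-Q$, which is the formula for $\nabla y$.

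Finally, $\sigma y=-(R+iKQ)/(Q^2+x_+)$. By the first row,
$$\begin{aligned}
(R+iKQ)\varrho&=i\big[(Q^2+\xi)(Q^2-x_+)+2aKQ^2\big]y+jQ\big[K(Q^2+\xi)-a(Q^2+x_-)\big]\\
&=(Q^2+x_+)\big(i(Q^2-\xi)y+jbQ\big).
\end{aligned}$$
This gives the formula for $Sy$. ∎

Now put
$$\begin{aligned}
v&=v_3Q^2+v_2Qy+v_1,&\qquad w&=w_4Q^3y+w_3Q^2+w_2Qy+w_1,\\
v^*&=v_3^\iota Q^2y+v_2^\iota Q+v_1^\iota y,&w^*&=w_4^\iota Q^3+w_3^\iota Q^2y+w_2^\iota Q+w_1^\iota y.
\end{aligned}$$
Since $R\notin\mathbb C(Q)$, also $y\notin\mathbb C(Q)$. By (8), $v$ and $v^*$ are therefore linearly independent over $\mathbb C$.

**Lemma 6.** *We have $D_{-i}v=w$ and $D_1w=NQ^2v$. The same equations hold for $v^*,w^*$.*

*Proof.* For a polynomial $g$ and a function $m$,
$$\nabla(g(Q)m)=g(Q)\nabla m+g'(Q)Rm,\qquad S(g(Q)m)=g(-iQ)\,Sm.\tag{13}$$
Write $\mu_1,\dots,\mu_5$ for $1,\,Qy,\,Q^2,\,Q^3y,\,Q^4$. From (11) and (13),
$$\begin{aligned}
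D_{-i}\mu_1&=-2\mu_3-(1+ea)\mu_2-(p+b)\mu_1,\\
D_{-i}\mu_2&=e\mu_4+(jb-2)\mu_3+(2a+b-T-i\xi)\mu_2-x_-\mu_1,\\
D_{-i}\mu_3&=(ea-3)\mu_4+(q-2a-3b)\mu_3+2x_+\mu_2,\\[4pt]
D_1\mu_1&=-j\mu_3+(ja-1)\mu_2-(T+b+i\xi)\mu_1,\\
D_1\mu_2&=-2\mu_4+(eb-2)\mu_3+(q+2a+b)\mu_2-x_-\mu_1,\\
D_1\mu_3&=e\mu_5-(3+ja)\mu_4+(i\xi-T-2a-3b)\mu_3+2x_+\mu_2,\\
D_1\mu_4&=-(4+eb)\mu_5+(4a+3b-p)\mu_4-3x_-\mu_3.
\end{aligned}$$
Thus $D_{-i}v=w$ is the definition (4). The equation $D_1w=NQ^2v$ is (5), since $G=H=0$.

The two columns of (11) are interchanged if we exchange $1$ with $y$ and apply $\iota$ to the parameters. The rules (13) contain no parameters, and $\iota$ fixes $N,G,H$. So the same computation proves the equations for $v^*,w^*$. ∎

Put $L=v\,\partial-w$ and $L^*=v^*\partial-w^*$. We define $\varphi$ by the vector
$$\boxed{\,f=(L\psi_1,\;L\psi_2,\;L^*\psi_1,\;L^*\psi_2)\,}\in u^{-1}\mathbb C(C)^4.$$
All constants involved are algebraic.

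**Proof of part (1).** Let $\psi\in\Lambda$. Then $\sigma\psi=\varepsilon\psi$ and $\sigma\partial\psi=-i\varepsilon\,\partial\psi$. By (10) and Lemma 6,
$$D_{1/\varepsilon}(v\,\partial\psi-w\psi)=(D_{-i}v-w)\,\partial\psi+(NQ^2v-D_1w)\,\psi=0.$$
The same holds for $L^*\psi$. So $f$ satisfies equation (1) with
$$\alpha=Q^2+Qy+T+b,\qquad\beta=-\varrho/\varepsilon.\tag{14}$$

It remains to show that the entries of $f$ are linearly independent. Suppose $L\psi+L^*\psi^*=0$ with $\psi,\psi^*\in\Lambda$. The coefficients of $L$ and $L^*$ lie in $\mathbb C(E)$. By Lemma 4(b),
$$LM\psi+L^*M\psi^*=0\qquad\text{for every }M\in\operatorname{End}\Lambda.$$
Let $\ell$ be any linear form on $\Lambda$, and take $M=\ell(\cdot)\psi_m$ for $m=1,2$. Then the operator $\ell(\psi)L+\ell(\psi^*)L^*$, of order at most one, kills both $\psi_1$ and $\psi_2$. Their Wronskian is nonzero, so this operator is zero. In particular,
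$$\ell(\psi)v+\ell(\psi^*)v^*=0.$$
Hence $\ell(\psi)=\ell(\psi^*)=0$. As $\ell$ was arbitrary, $\psi=\psi^*=0$.

Lemma 1 now applies. ∎

This answers Terracini's question.

## 6. Inflections, degree and birationality

### 6.1. The points of $U$

The function $Q$ has degree $24$ on $C$ and degree $2$ on $E$, so $\deg\pi=12$. The map $\pi$ is unramified on $U$, because
$$\omega:=\frac{dQ}R=\frac{d\tau}{\lambda s}$$
has no zeros there.

By (12), $y$ has degree at most $2$ on $E$, hence exactly $2$. It takes the values $\pm1$ at the two poles of $Q$. So its polar divisor $Y$ on $C$ has degree $24$ and lies in $U$. By (11), the sheaf $\mathcal O_U(Y)=\mathcal O_U+\mathcal O_U\,y$ is preserved by $\nabla$ and, $\sigma$-semilinearly, by $S$. The functions $v,w,v^*,w^*$ are sections of it.

Let $P\in U$. Choose $A\in\mathbb C(C)$ that is a local equation of $Y$ at every point $\sigma^lP$. Then $\hat f=Af$ is regular at these points. It satisfies (1) with coefficients
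$$\hat\alpha=Q^2-A\,\nabla(1/A),\qquad\hat\beta=-\varepsilon^{-1}A\,S(1/A),$$
which are also regular there.

By (3), the nonzero function $\det(\hat f,\sigma\hat f,\sigma^2\hat f,\sigma^3\hat f)$ has regular logarithmic derivative at $P$. It is therefore a unit at $P$. In particular,
$$\min_m\operatorname{ord}_Pf_m=-\operatorname{mult}_PY.\tag{15}$$

The order of $\hat\beta$ at $P$ is the multiplicity $Z(P)$ of the effective divisor
$$Z=(\operatorname{div}\varrho+Y-\sigma^*Y)|_U.$$
On $E$, the function $\varrho$ has a double pole at each pole of $Q$. So $Z$ is the pullback of an effective divisor of degree $4$ on the affine part of $E$. That divisor is invariant under the fixed-point-free involution $(Q,R)\mapsto(-Q,-R)$, which commutes with $\sigma$, sends $y$ to $-y$ and fixes $\varrho$. Hence $\deg Z=48$, and $Z(P)\le2$ for all $P$.

By (2), the vanishing sequence at $P\in U$, with $\nu_0=0$, satisfies
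$$\nu_{l+1}-\nu_l=1+Z(\sigma^lP)\le3\qquad(l=0,1,2).\tag{16}$$

### 6.2. The points $P_h$

Let $V$ be the span of the entries of $f$, and let $z$ be the coordinate used in Lemma 4. Orders are taken with respect to $s$, so $\operatorname{ord}z=3$.

Since $2n+1\notin\mathbb Z$, the space $\Lambda$ has a Frobenius basis
$$\psi_-\in z^{-n}\mathbb C[[z]],\qquad\psi_+\in z^{n+1}\mathbb C[[z]].$$
By Lemma 4(c) we may take $\psi_+=\psi_2-\tau_h\psi_1$. Then $V=V_-\oplus V_+$, where $V_\pm=\langle L\psi_\pm,L^*\psi_\pm\rangle$.

As Laurent series in $z$, the functions $v,v^*$ have poles of order at most $2$, and $w,w^*$ have poles of order at most $3$. So the orders of nonzero elements of $V_\pm$ lie in $o_\pm+3\mathbb Z_{\ge0}$, where
$$o_-=-3n-9,\qquad o_+=3n-6.$$
These two sets are disjoint, since $o_+-o_-=4+12k$.

Every nonzero $g\in V$ satisfies $\sigma g/g=(\partial g/g-\alpha)/\beta$. By (14), the value of this quotient at $P_h$ is $i\varepsilon$, independently of $g$. Since $\sigma s=-is$, all orders occurring in $V$ are congruent modulo $4$. The two orders occurring in $V_\pm$ are thus congruent modulo $12$. So the four orders of $V$ are bounded below by
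$$o_-,\quad o_-+12,\quad o_+,\quad o_++12.\tag{17}$$
These bounds have sum $-6$.

We compute the actual sum $\Sigma$ of the four orders from the osculating flag. The Wronskian of $f$ with respect to $\partial=d/dz$ has order $\Sigma-18$. By (2) it equals $\beta_0^3\beta_1^2\beta_2\Delta$, and each $\beta_l$ has order $-6$. Hence
$$\Sigma=\operatorname{ord}\Delta-18.$$
Since $\sigma\omega=i\omega$ and $\sigma$ fixes $P_h$, equation (3) gives
$$\operatorname{ord}\Delta=\sum_{l=0}^3\operatorname{Res}_{P_h}\sigma^l(\alpha\omega)=4\operatorname{Res}_{P_h}(\alpha\omega).$$
The form $Q^2\omega$ has residue zero, because $\sigma$ multiplies it by $-i$. Also $Qy\sim-R/Q\sim1/z$ and $\omega=dz$. So $\operatorname{Res}_{P_h}(\alpha\omega)=3$, and $\Sigma=-6$.

All the bounds (17) are therefore attained. Subtracting $o_-$ gives the orders $\{0,12,4+12k,16+12k\}$, which proves part (3). Together with (15), this gives
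$$\deg\varphi^*\mathcal O(1)=24+8(3n+9)=100+48k.\tag{18}$$

Finally, $f_2-\tau_hf_1$ and $f_4-\tau_hf_3$ lie in $V_+$, and $o_+>o_-$. So $\varphi(P_h)$ lies on the line
$$\{(z_1:z_2:z_3:z_4)\;:\;z_2=\tau_hz_1,\ z_4=\tau_hz_3\}.$$
These eight lines are pairwise disjoint, so the eight points $\varphi(P_h)$ are distinct.

### 6.3. Birationality

Let $\bar\varphi:C\to\widetilde X_k$ be the induced map to the normalization of $X_k$. The vanishing sequence at a point $P$ is the ramification index of $\bar\varphi$ at $P$ times the vanishing sequence at $\bar\varphi(P)$. By part (3), the index at $P_1$ divides $4$.

Suppose this index is even. Then there is a local holomorphic involution $\kappa$ at $P_1$, with derivative $-1$, such that $\varphi\kappa=\varphi$. The germ $\gamma=\kappa\sigma^2$ has derivative $1$, so
$$\gamma(s)=s\exp\eta(s),\qquad\eta(0)=0.$$
We have $\varphi\gamma=\varphi\sigma^2\ne\varphi$, so $\eta$ is not identically zero.

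Let $g(s)$ be a holomorphic lift of $\varphi$, in coordinates for which its entries have orders $\nu_0,\dots,\nu_3$. Put $\theta=s\,d/ds$. Then
$$g(\gamma(s))=\sum_{m\ge0}\frac{\eta^m}{m!}\,\theta^mg.$$
By (2), the point $\varphi(\sigma^2P)$ lies in the osculating plane at $P$. Therefore
$$0=\det(g,\theta g,\theta^2g,g\circ\gamma)=\sum_{m\ge3}\frac{\eta^m}{m!}\det(g,\theta g,\theta^2g,\theta^mg).$$
Each determinant on the right has order at least $\sum\nu_l$. For $m=3$ equality holds, by the Vandermonde formula. So the term $m=3$ has strictly smaller order than all the others, which is a contradiction.

Thus $\bar\varphi$ is unramified at $P_1$. It follows that every point in the fibre of $\bar\varphi$ through $P_1$ has $\nu_1\ge4$. By (16), this fibre does not meet $U$. By §6.2, it contains no other $P_h$. Hence $\deg\bar\varphi=1$. With (18), this proves part (2) and completes the proof of the Theorem. ∎

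## 7. Complements

**Higher order polar degrees.** For a curve of degree $r_0$ and genus $g$, the degree of the first polar class of order $l$ is
$$r_l=(l+1)\big(r_0+l(g-1)\big)-\sum_{m<l}(l-m)\kappa_m,$$
where $\kappa_m=\sum_P(\nu_{m+1}-\nu_m-1)$; see [P, §6]. By (16) and part (3), $(\kappa_0,\kappa_1)$ equals $(72,104)$ for $k=0$ and $(136,\,96k-24)$ for $k\ge1$. Hence
$$(r_0,r_1,r_2)=\begin{cases}(100,\;144,\;100),&k=0,\\(100+48k,\;80+96k,\;100+48k),&k\ge1.\end{cases}$$

**Duality.** By (2), the osculating plane at a general point $P$ contains the tangent line at $\sigma P$. So a general osculating plane of $X_k$ is tangent to $X_k$ at a second point. Dually, the curve $X_k^{(2)}$ of osculating planes is also tangentially degenerate. Its degree is $r_2=100+48k$.

**What remains open.** We do not determine the least degree of a tangentially degenerate space curve. Nor do we decide whether a tangentially degenerate complex curve can span $\mathbb P^r$ for some $r\ge4$.
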